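\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\d{{\rm d}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\sA{\mathsf{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Observability inequality and the Brjuno condition]{Observability inequality, corners and the Brjuno condition for heat equations}
\author{Claude}
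\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the observability of heat equations on a smooth bounded domain of $\R^d$, $d\ge2$, from sets of finite $(d-1)$-dimensional measure. Only the values of the solution are observed, and no Hausdorff content can decide this critical case. Suppose that the observation set, alone or together with the boundary, contains an arbitrarily small corner of angle $\pi\theta$. We prove that if $\theta$ is a Brjuno number, then the observability inequality holds in every positive time, uniformly over bounded space-time potentials and drifts. If $\theta$ is not a Brjuno number, this uniform inequality fails for two radii of a disc. As a consequence, when $d\ge3$, every smooth hypersurface that crosses the boundary at an angle which is not locally constant is observable. We also show that the heat equation on the unit square is observable from the parabola $x_2=x_1^2$ and from every line of Brjuno inclination. This addresses a question of Green, Le Balc'h, Martin and Orsoni.

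The proof combines a frequency estimate at the corner, an approximation of the rescaled solution by Hermite functions in a narrow range of degrees, and a small divisor estimate for these functions. The Brjuno sum appears as the total time used by the resulting iteration. The counterexample is a cascade of modes which uses the same amount of time, up to a constant factor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An observability inequality estimates the final state of a solution by the data that a sensor records. It is the dual form of null controllability, and a basic problem is to decide which sensors satisfy it.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with $C^\infty$ boundary. Consider the heat equation
\begin{equation}\label{heat}
\partial_tu=\Delta u\ \text{ in }(0,T)\times\Omega,\qquad u=0\ \text{ on }(0,T)\times\partial\Omega,\qquad u(0)\in L^2(\Omega).
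\end{equation}
A set $E\subset\overline\Omega$ is called \emph{observable} if, for every $T>0$, there is $C_{obs}>0$ such that all solutions satisfy
\begin{equation}\label{obs-sup}
\|u(T)\|_{L^2(\Omega)}\le C_{obs}\int_0^T\sup_{x\in E}|u(t,x)|\,\d t.
\end{equation}

We recall the results closest to ours. Nonempty open sets are observable \cite{FI,LR}, and so are sets of positive Lebesgue measure \cite{AEWZ}. For the latter, bounded space-time potentials were treated recently in \cite{WZ}. Burq and Moyano \cite{BM} reached sets of Hausdorff dimension slightly below $d$. Green, Le Balc'h, Martin and Orsoni \cite{GLMO} reached all sets of dimension greater than $d-1$. Huang, Wang and Wang \cite{HWW} entered the critical dimension $d-1$ by means of the gauge functions
\[
t^{d-1}\Big(\log\frac1t\Big)^{-\beta}\Big(\log\log\frac1t\Big)^{-\alpha}.
\]
They proved that compact sets of positive content are observable when $\beta=\frac32$ and $\alpha>\frac52$. Xie \cite{Xie} improved this to $\beta>\frac12$.

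All these sets have infinite $(d-1)$-dimensional measure. A hypersurface has zero content for each of the above gauges, and its size cannot decide whether it is observable, since nodal sets of eigenfunctions are not. One can avoid this obstruction by observing the normal derivative as well \cite{GL}, or, for approximate controllability, by letting the hypersurface oscillate \cite{CZ}. For a fixed sensor which records only values, the published examples known to us rest on separation of variables. They are the well chosen points of an interval found by Dolecki \cite{Dolecki}, and products of such points with other sets in cylindrical domains \cite{Samb,GLMO}. It is stressed in \cite{HWW} that no content accounts for these examples. In \cite[Section 1.2]{GLMO} it is left open whether a line of irrational slope, or a parabola, is observable in the unit square.

This leads to the following question. \emph{Which hypersurfaces are observable in a general domain, and which geometric quantity replaces the Hausdorff content?}

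We study this question for the whole family of equations
\begin{equation}\label{heat-ab}
\partial_tu=\Delta u+b(t,x)\cdot\nabla u+a(t,x)u,\qquad u|_{\partial\Omega}=0,
\end{equation}
with bounded complex coefficients, asking for a constant that depends on $a$ and $b$ only through their bounds. The relevant quantity turns out to be an angle. Our findings are as follows.

First, one corner suffices, in any domain and any dimension, provided that its angle divided by $\pi$ is a Brjuno number. One of the two faces of the corner may be the boundary itself.

Second, the Brjuno condition is the exact threshold: for every other angle, the uniform inequality fails in the disc. The same condition is the threshold for the linearization of holomorphic germs \cite{Brjuno,Yoccoz}.

Third, for $d\ge3$ the arithmetic usually disappears. A hypersurface that meets the boundary at a varying angle always meets it somewhere at a Brjuno angle. In contrast, if a smooth level hypersurface stays away from the boundary, or meets it only at rational angles, then it fails to observe some equation \eqref{heat-ab}.

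The qualitative role of irrational angles is known for elliptic equations. Nodal lines on a surface cross at rational angles \cite{Cheng}. A solution of the Helmholtz equation that vanishes on two hypersurfaces crossing at an irrational angle is zero \cite{FGJ}. Small divisors occur in the related Goursat problem \cite{ER}. We need a quantitative parabolic form of this rigidity, with an error small enough to be compensated by dissipation.

\section{Main results}

\subsection{Corners}\

For $M\ge0$, let $\cS_M[t',t'']$ be the set of all solutions of \eqref{heat-ab} on $[t',t'']$ with $u(t')\in L^2(\Omega)$, for all measurable complex $a,b$ with $|a|\le M$ and $|b|\le M$. These solutions are continuous on $(t',t'']\times\overline\Omega$. If a smooth function vanishes on $\partial\Omega$ and satisfies
\begin{equation}\label{diff-ineq}
|\partial_tu-\Delta u|\le M(|u|+|\nabla u|),
\end{equation}
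then it belongs to $\cS_M$, by a pointwise choice of $a$ and $b$.

\begin{definition}
Let $E\subset\overline\Omega$ be compact with finite $(d-1)$-dimensional Hausdorff measure, and let $L^2(E)$ refer to that measure. We call $E$ \emph{robustly observable} if, for all $T>0$ and $M\ge0$, there is $C_{obs}>0$ such that
\begin{equation}\label{obs}
\|u(T)\|_{L^2(\Omega)}\le C_{obs}\int_0^T\|u(t)\|_{L^2(E)}\,\d t\qquad\text{for all }u\in\cS_M[0,T].
\end{equation}
\end{definition}

Taking $M=0$, we see that a robustly observable set is observable.

\begin{definition}
Let $\Pi\subset\R^d$ be a hyperplane through $0$, and let $\Pi^+$ be a closed half of $\Pi$ whose edge contains $0$. A \emph{face} at $p\in\overline\Omega$, tangent to $\Pi$, is a set
\[
F=\Phi(\Pi^+\cap\overline{B_{\rho_0}})\subset\overline\Omega,
\]
where $\rho_0>0$, $\Phi$ is of class $C^{1,\alpha}$ for some $\alpha\in(0,1]$, $\Phi(0)=p$, and $D\Phi(0)$ is the identity on $\Pi$. We say that $E$ has a \emph{corner of angle $\pi\theta$} at $p$ if $E\cup\partial\Omega$ contains two faces at $p$ whose tangent hyperplanes make the angle $\pi\theta$, $0<\theta<1$.
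\end{definition}

In the plane, a face is simply a $C^{1,\alpha}$ arc issuing from $p$.

\begin{definition}
An irrational number $\theta$ is a \emph{Brjuno number} if the denominators $q_k$ of its continued fraction convergents satisfy
\[
\sum_k\frac{\log q_{k+1}}{q_k}<\infty.
\]
It is \emph{Diophantine} if $\dist(m\theta,\Z)\ge cm^{-\kappa}$ for some $c,\kappa>0$ and all $m\ge1$.
\end{definition}

Diophantine numbers are Brjuno numbers. The set of numbers that are not Brjuno numbers has Hausdorff dimension zero.

\begin{theorem}\label{thm-corner}
$(i)$ If $E$ has a corner of angle $\pi\theta$ and $\theta$ is a Brjuno number, then $E$ is robustly observable. If $\theta$ is Diophantine, one can take $C_{obs}=\exp(C(1+T^{-3}))$ with $C$ independent of $T$.

$(ii)$ Suppose that $\theta\in(0,1)$ is not a Brjuno number. Let $\Omega\subset\R^2$ be the unit disc, and let $E$ consist of two radii making the angle $\pi\theta$. Then for all $T>0$ and $M>0$ there are $u_n\in\cS_M[0,T]$ such that
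\[
\sup_n\sup_{[0,T]\times E}|u_n|<\infty\qquad\text{and}\qquad\|u_n(T)\|_{L^2(\Omega)}\to\infty.
\]
\end{theorem}

\begin{remark}
$(i)$ Thus $\theta$ is a Brjuno number if and only if every corner of angle $\pi\theta$, in every smooth planar domain, is robustly observable. The faces may be as small as we like.

$(ii)$ The second conclusion concerns the uniform inequality \eqref{obs}. For irrational $\theta$, the coefficients in the counterexample are complex and depend on $t$ and $n$. We do not claim that the Brjuno condition is necessary for the single equation \eqref{heat}.
\end{remark}

\begin{remark}(Strategy for proving Theorem \ref{thm-corner})

\emph{Step 1: Vanishing order.} Suppose that $\|u(t)\|_{L^2}$ loses at most a factor $e^N$ during a time $1/N$. We show that $u$ then vanishes to order at most $CN$ at the corner (Proposition \ref{prop-freq}). This step adapts the Gaussian frequency function of Poon \cite{Poon}; see also \cite{EFV,Phung}.

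\emph{Step 2: Small divisors.} A Hermite function of degree $k$ is controlled by its traces on two half-hyperplanes. The loss is essentially $\max_{1\le m\le k}\dist(m\theta,\Z)^{-1}$ (Lemma \ref{lem-hermite}).

\emph{Step 3: Propagation of smallness.} To single out one degree, as in the qualitative argument, one may have to pass to the scale $e^{-CN}$. This costs $e^{CN^2}$, which is too much for any iteration. We stop at a much larger scale, where about $\sqrt N$ degrees are still present (more, if the divisors are very small), and separate them by their dependence on time (Proposition \ref{prop-local}).

\emph{Step 4: Iteration.} If \eqref{obs} failed, the norm of a solution would blow up backward in time, within a time bounded by a tail of the Brjuno sum. This is a version, without spectral projectors, of the summability argument of Duyckaerts and Miller \cite{DM}.

For $(ii)$, we pass from one nearly invisible mode to the next by means of bounded lower order terms, in the spirit of Meshkov \cite{Meshkov}. The mode of order $q_k$ can be kept for a time comparable to $(\log q_{k+1})/q_k$.
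\end{remark}

\subsection{Cross-sections}\

A \emph{cross-section} is a nonempty set $\Sigma=\{x\in\overline\Omega:\psi(x)=0\}$, where $\psi\in C^\infty(\overline\Omega;\R)$, $\nabla\psi\ne0$ on $\Sigma$, and $\nabla\psi$ is nowhere normal to $\partial\Omega$ on $\Gamma:=\Sigma\cap\partial\Omega$. For $p\in\Gamma$, the \emph{contact angle} $\pi\theta(p)\in(0,\pi)$ is the angle between $\nabla\psi(p)$ and the inner normal at $p$.

\begin{theorem}\label{thm-section}
Let $\Sigma$ be a cross-section of $\Omega$.

$(i)$ If $\theta(p)$ is a Brjuno number for some $p\in\Gamma$, then $\Sigma$ is robustly observable. In particular, this is so whenever $\theta$ is not locally constant on $\Gamma$.

$(ii)$ If $\Gamma$ is empty, or $\theta$ takes only rational values, then $\Sigma$ is not robustly observable. Indeed, some equation \eqref{heat-ab} with bounded coefficients independent of $t$ has a nonzero stationary solution that vanishes on $\Sigma$.
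\end{theorem}

\begin{remark}
When $d\ge3$, the cross-sections whose contact angle is not locally constant form an open dense set among those that reach the boundary. Theorem \ref{thm-section} decides robust observability for every cross-section, with one exception: $\theta$ is locally constant, none of its values is a Brjuno number, and one of them is irrational. We leave this case open for general geometries.
\end{remark}

Here are two consequences for the equation \eqref{heat}.

\begin{corollary}\label{cor-ex}
$(i)$ Let $\Omega\subset\R^d$, $d\ge3$, be an ellipsoid with distinct semi-axes. The section of $\Omega$ by a hyperplane meeting it is observable if and only if that hyperplane is not a hyperplane of symmetry.

$(ii)$ On the square $(0,1)^2$, the parabola $x_2=x_1^2$ is observable. So is every line crossing the square with slope $\tan\pi\theta$, where $\theta$ is a Brjuno number. This includes every algebraic slope for which $\theta$ is irrational.
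\end{corollary}

Applications to linear and semilinear null controllability are given in Section \ref{sec-control}.

\section{Frequency function and vanishing order}\label{sec-freq}

In this section and the next, we fix $M$ and a corner at $p$ with faces $F_1,F_2$. Constants $C$ depend only on these data and on $\Omega$. We write $\|\cdot\|$ for the $L^2$ norm on $\Omega$ or on $\R^d$.

\subsection{Preliminaries and local coordinates}\

Let $u\in\cS_M[t',t'']$ with $0<t''-t'\le1$. We use two known facts. First, $\partial_tu$ and $\nabla^2u$ are square integrable away from $t=t'$, and
\begin{equation}\label{energy}
\|u(t)\|+(t-t')^{1/2}\|\nabla u(t)\|\le C\|u(t')\|,\qquad t'<t\le t''.
\end{equation}
Second, for each ball $\omega\subset\Omega$ there is $C_\omega$, depending also on $\Omega$ and $M$, such that
\begin{equation}\label{FI}
\|u(t'')\|^2\le e^{C_\omega/(t''-t')}\int_{t'}^{t''}\!\!\int_\omega|u|^2\,\d x\,\d t.
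\end{equation}
This is the usual consequence of the global Carleman estimate of \cite{FI}, applied to the real and imaginary parts of $u$; see also \cite[Section 1]{FCG}.

If $p\in\Omega$, we translate $p$ to the origin. If $p\in\partial\Omega$, we take boundary normal coordinates $(x',x_d)$ centered at $p$, with orthogonal differential at $p$. In these coordinates, $\Delta$ equals $\dv(A\nabla\cdot)$ up to first order terms, where $A=\operatorname{diag}(A',1)$. We extend $u$ oddly and $A$ evenly in $x_d$. In both cases we obtain, in a ball $B_{R_1}$ with $R_1\le1$,
\begin{equation}\label{local}
|\partial_tu-\dv(A\nabla u)|\le C(|u|+|\nabla u|),
\end{equation}
where $A$ is real, symmetric and Lipschitz, and $A(0)=I$. Norms change by bounded factors, and the faces remain faces with the same angle. After shrinking them, we may assume that
\[
F_i=\Phi_i(\Pi_i^+\cap\overline{B_{\rho_0}})\subset B_{R_1},\qquad|D\Phi_i-I|\le\tfrac1{10},\qquad i=1,2.
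\]

\subsection{Self-similar variables}\

Let $N\ge1$, and assume that
\begin{equation}\label{hyp}
u\in\cS_M[0,1/N],\qquad\|u(0)\|=1,\qquad\|u(1/N)\|\ge e^{-N}.
\end{equation}
Let $R_0\in(0,R_1)$ be a small constant, to be fixed in Proposition \ref{prop-freq}. Choose a ball $\omega\subset\Omega$ whose image in our coordinates lies in $B_{R_0/40}$. By \eqref{energy}, $\|u(\frac3{4N})\|\ge e^{-N}/C$. Hence \eqref{FI} provides a power of two $\Lambda\ge1$, independent of $N$ and $u$, and a time $t_1\in[\frac1{2N},\frac3{4N}]$ such that
\begin{equation}\label{seed}
\|u(t_1)\|_{L^2(\omega)}\ge e^{-\gamma},\qquad\text{where}\quad L:=\Lambda N,\quad\gamma:=L/1600.
\end{equation}
For $\tau\ge0$, set
\[
r=R_0L^{-1/2}e^{-\tau},\qquad R=R_0e^{-\tau/2},\qquad Y=R/r=L^{1/2}e^{\tau/2},
\]
and $t(\tau)=t_1+(r(1)^2-r(\tau)^2)/4$. Then $t(\tau)\in[\frac1{4N},\frac1N]$. Fix $\chi\in C_c^\infty(B_1;[0,1])$ with $\chi=1$ on $B_{1/2}$, and define
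\[
w(\tau,y)=r^{d/2}e^{-|y|^2/2}\chi(y/Y)\,u(t(\tau),ry),\qquad y\in\R^d.
\]
By \eqref{energy}, $\|w(\tau)\|\le C$.

Let $\cH=\frac12(-\Delta+|y|^2)$ be the harmonic oscillator. Put $\|\varphi\|_1=\|\cH^{1/2}\varphi\|$, and let $\|\cdot\|_{-1}$ be the dual norm. Since $\cH\ge d/2$, we have $\|\varphi\|\le\|\varphi\|_1$. We also set
\[
\sA=A(ry),\qquad X=(\sA-I)y,\qquad V=|y|^2-X\cdot y,\qquad S=\tfrac12\big(-\dv(\sA\nabla\cdot)+V\big).
\]
On the support of $w$ we have $r|y|\le R$. Therefore, almost everywhere on that set,
\begin{equation}\label{coef}
\begin{gathered}
|\sA-I|+|\partial_\tau\sA|+|DX|+|X||\nabla\sA|\le CR,\qquad|X|\le CR|y|,\\
\big|V-|y|^2\big|+|\partial_\tau V|+|\dv(VX)|\le CR|y|^2.
\end{gathered}
\end{equation}
Here and in the next lemma, $C$ does not depend on $R_0$, $\Lambda$ or $N$.

\begin{lemma}\label{lem-w}
The function $w$ satisfies
\[
\partial_\tau w=X\cdot\nabla w-Sw+f,\qquad\|f\|\le Cr\|w\|_1+Ce^{-Y^2/8}.
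\]
\end{lemma}

\begin{proof}
Put $U(\tau,y)=u(t(\tau),ry)$. Since $r'=-r$ and $t'=r^2/2$, \eqref{local} gives
\[
\partial_\tau U=\tfrac12\dv(\sA\nabla U)-y\cdot\nabla U+O(r)(|\nabla U|+|U|).
\]
Let $\tilde w=r^{d/2}e^{-|y|^2/2}U$. Using $\dv(\sA y)=d+O(r|y|)$, we find
\[
\partial_\tau\tilde w=X\cdot\nabla\tilde w-S\tilde w+O(r)\big(|\nabla\tilde w|+(1+|y|)|\tilde w|\big).
\]
Now multiply by $\chi(y/Y)$. The terms in which a derivative falls on the cutoff are supported in $Y/2\le|y|\le Y$. They are bounded by $Cr^{d/2}e^{-Y^2/8}(|U|+|\nabla U|)$. Their $L^2$ norm is thus at most $Ce^{-Y^2/8}(\|u\|+r\|\nabla u\|)$. This is at most $Ce^{-Y^2/8}$, by \eqref{energy} and $r\le N^{-1/2}$.
\end{proof}

\subsection{A bound for the frequency}\

Where $w(\tau)\ne0$, define
\[
h(\tau)=\log\|w(\tau)\|,\qquad\cN(\tau)=\frac{\langle Sw,w\rangle}{\|w\|^2}.
\]
If $R_0$ is small, \eqref{coef} gives $\frac12\|w\|_1^2\le\langle Sw,w\rangle\le2\|w\|_1^2$. In particular $\cN\ge\frac12$.

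\begin{proposition}\label{prop-freq}
One can fix $R_0$, $C_1$ and $N_0$, with $C_1R_0\le\frac12$, so that the following holds. If $N\ge N_0$ and $u$ satisfies \eqref{hyp}, then for $\tau\ge1$,
\begin{equation}\label{freq-bound}
\cN(\tau)\le L,\qquad\|w(\tau)\|\ge e^{-L\tau}.
\end{equation}
Moreover, for almost every $\tau\ge1$,
\begin{gather}
|h'+\cN|\le C_1R\cN,\qquad\cN'\le C_1R\cN,\label{freq-ode}\\
\|\partial_\tau w+\cH w\|_{-1}\le CR\|w\|_1.\label{almost}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1. Differential inequalities.} Write $H=\|w\|^2$ and $J=\langle Sw,w\rangle$. By the regularity of $u$, both are locally absolutely continuous. Integrating by parts, we get
\begin{align*}
2\re\langle Sw,X\cdot\nabla w\rangle={}&\re\int(\sA\nabla w)_j\,(\partial_jX_k)\,\partial_k\bar w-\frac12\int(\dv X)\,\sA\nabla w\cdot\nabla\bar w\\
&-\frac12\int\big((X\cdot\nabla)\sA\big)\nabla w\cdot\nabla\bar w-\frac12\int\dv(VX)|w|^2,
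\end{align*}
with summation over $j,k$. By \eqref{coef}, this is $O(R)J$. Likewise $\re\langle w,X\cdot\nabla w\rangle=O(R)H$, and the $\tau$-derivatives of the coefficients of $S$ contribute $O(R)J$ to $J'$. So Lemma \ref{lem-w} yields
\begin{equation}\label{HJ}
\tfrac12H'=\re\langle w,f-Sw\rangle+O(R)H,\qquad\tfrac12J'=\re\langle Sw,f-Sw\rangle+O(R)J.
\end{equation}
Since $(S-\cN)w$ is orthogonal to $w$, it follows that
\begin{equation}\label{Nprime}
\tfrac12H\cN'=\re\langle(S-\cN)w,f\rangle-\|(S-\cN)w\|^2+O(R)J\le\tfrac14\|f\|^2+CRJ.
\end{equation}

Call $\tau$ \emph{admissible} if $h(\tau)\ge-Y^2/16=-100\gamma e^\tau$. If $N$ is large in terms of $R_0$, then $e^{-Y^2/16}\le r$ for all $\tau\ge0$. At admissible times, Lemma \ref{lem-w} then gives
\begin{equation}\label{f-small}
\|f\|\le Cr\|w\|_1\le CR\|w\|_1.
\end{equation}
By \eqref{HJ}, \eqref{Nprime} and $\cN\ge\frac12$, the inequalities \eqref{freq-ode} hold at almost all admissible times, with $C_1$ independent of $R_0$. We now fix $R_0$ so small that $C_1R_0\le\frac12$. Then, at almost all admissible times,
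\begin{equation}\label{hprime}
-\tfrac32\cN\le h'\le-\tfrac12\cN.
\end{equation}

\emph{Step 2. All times are admissible.} We have $t(1)=t_1$. On $|y|\le R_0/(40r(1))$, the cutoff at $\tau=1$ equals one and $|y|^2/2\le e^2\gamma/2<3.7\gamma$. Hence \eqref{seed} gives $h(1)\ge-5\gamma$ for large $N$. Also $h\le\log C\le\gamma$.

By \eqref{hprime}, $h$ increases as $\tau$ decreases from $1$ through admissible times. So all of $[0,1]$ is admissible, and
\[
\int_0^1\cN\,\d\tau\le2(h(0)-h(1))\le12\gamma.
\]
Thus $\cN\le12\gamma$ at some point of $[0,1]$. Note that $\int_0^\infty C_1R\,\d\tau\le1$. As long as the times $\tau\ge1$ remain admissible, Gronwall's lemma and \eqref{hprime} give
\[
\cN(\tau)\le12e\gamma\le33\gamma,\qquad h(\tau)\ge-5\gamma-50\gamma(\tau-1)\ge-50\gamma\tau.
\]
Since $50\gamma\tau<100\gamma e^\tau$, admissibility is never lost. This proves \eqref{freq-bound} and \eqref{freq-ode}.

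Finally, $\partial_\tau w+\cH w=X\cdot\nabla w+(\cH-S)w+f$. Pairing this with a test function and using \eqref{coef} and \eqref{f-small}, we obtain \eqref{almost}.
\end{proof}

\section{Observability from a corner}\label{sec-corner}

\subsection{Small divisors and Hermite functions}\

For irrational $\theta$ and $n\ge1$, put
\[
\delta(n)=\min_{1\le m\le n}\dist(m\theta,\Z).
\]

\begin{lemma}\label{lem-brjuno}
An irrational $\theta$ is a Brjuno number if and only if
\[
\sum_{j\ge0}2^{-j}\log\frac1{\delta(2^j)}<\infty.
\]
In that case $\log(1/\delta(n))=o(n)$.
\end{lemma}

\begin{proof}
By the best approximation property of convergents, $(2q_{k+1})^{-1}<\delta(n)<q_{k+1}^{-1}$ when $q_k\le n<q_{k+1}$. So the sum is at most $\sum_k2q_k^{-1}\log(2q_{k+1})$, and $\sum_kq_k^{-1}<\infty$. Conversely, choose $j$ with $q_k\le2^j<2q_k$. The $j$-th term is at least $(\log q_{k+1})/(2q_k)$. Each $j$ is chosen at most twice, because $q_{k+2}\ge2q_k$. The last assertion follows from the monotonicity of $\delta$.
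\end{proof}

Let $\mathcal V_k=\ker(\cH-k-\frac d2)$. Its elements are products of $e^{-|y|^2/2}$ with polynomials of degree at most $k$, and they have parity $(-1)^k$. The space $\mathcal V_k$ is invariant under orthogonal maps.

\begin{lemma}\label{lem-hermite}
Let $n\ge1$, $0\le k\le n$ and $\varphi\in\mathcal V_k$. Then
\[
\|\varphi\|\le\frac{Cn^{1/4}}{\delta(n)}\Big(\|\varphi\|_{L^2(\Pi_1^+)}+\|\varphi\|_{L^2(\Pi_2^+)}\Big).
\]
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the reflection in $\Pi_i$. We first claim that
\begin{equation}\label{even}
\|\varphi+\varphi\circ\sigma_i\|\le Cn^{1/4}\|\varphi\|_{L^2(\Pi_i^+)}.
\end{equation}
Rotate so that $\Pi_i=\{y_d=0\}$, and write $\varphi=\sum_{j\le k}e_j(y_d)g_j(y')$. Here $e_j$ are the normalized Hermite functions on $\R$. The $g_j$ belong to distinct eigenspaces of the oscillator on $\R^{d-1}$, so they are orthogonal. We have $e_j(0)=0$ for odd $j$, and
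\[
e_{2j}(0)^2=\pi^{-1/2}4^{-j}\binom{2j}j\ge c(j+1)^{-1/2}.
\]
Using also the parity of $\varphi$, we obtain
\[
2\|\varphi\|_{L^2(\Pi_i^+)}^2=\|\varphi\|_{L^2(\Pi_i)}^2\ge cn^{-1/2}\sum_{j\text{ even}}\|g_j\|^2=\frac c4n^{-1/2}\|\varphi+\varphi\circ\sigma_i\|^2.
\]
This is \eqref{even}.

The map $\sigma_1\sigma_2$ is a rotation by $\pm2\pi\theta$ in the plane $(\Pi_1\cap\Pi_2)^\perp$. Expand $\varphi=\sum_{|m|\le k}\varphi^{(m)}$ in a Fourier series in the polar angle of that plane. Since $|e^{2\pi im\theta}-1|\ge4\dist(m\theta,\Z)$,
\[
4\delta(n)\|\varphi-\varphi^{(0)}\|\le\|\varphi\circ\sigma_1\sigma_2-\varphi\|\le\|\varphi+\varphi\circ\sigma_1\|+\|\varphi+\varphi\circ\sigma_2\|.
\]
Moreover, $2\varphi^{(0)}$ is the angular average of $\varphi+\varphi\circ\sigma_1$. The lemma now follows from \eqref{even}.
\end{proof}

The next lemma passes from flat faces to curved ones. Write $F_i^r=r^{-1}F_i$.

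\begin{lemma}\label{lem-trace}
Let $0<r\le1$. For $\varphi\in H^1(\R^d)$,
\begin{equation}\label{trace}
\|\varphi\|_{L^2(F_i^r)}^2\le C\|\varphi\|\,\|\nabla\varphi\|.
\end{equation}
For $n\ge1$ and $P\in\bigoplus_{k\le n}\mathcal V_k$,
\begin{equation}\label{flat}
\|P\|_{L^2(\Pi_i^+)}\le C\|P\|_{L^2(F_i^r)}+Cr^\alpha n^C\|P\|.
\end{equation}
\end{lemma}

\begin{proof}
The set $F_i^r$ lies in the graph of a $1$-Lipschitz function over $\Pi_i$. Integrating the derivative of $|\varphi|^2$ along lines normal to $\Pi_i$ gives \eqref{trace}.

The operators $y_j$ and $\partial_j$ raise the Hermite degree by at most one, and have norm at most $C\sqrt n$ on functions of degree at most $n$. By the Sobolev embedding,
\begin{equation}\label{pointwise}
|P(y)|+|\nabla P(y)|\le Cn^C(1+|y|)^{-d-2}\|P\|.
\end{equation}
The map $\Phi_i^r(y)=\Phi_i(ry)/r$ is uniformly bi-Lipschitz from $\Pi_i^+\cap\overline{B_{\rho_0/r}}$ onto $F_i^r$. It satisfies
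\[
|\Phi_i^r(y)-y|\le\min\{|y|/10,\ Cr^\alpha|y|^{1+\alpha}\}.
\]
By \eqref{pointwise}, the $L^2$ norm of $P\circ\Phi_i^r-P$ on $\Pi_i^+\cap B_{\rho_0/r}$ is at most $Cr^\alpha n^C\|P\|$. The same bound holds for the norm of $P$ on the rest of $\Pi_i^+$. This proves \eqref{flat}.
\end{proof}

We also need an elementary fact. There is an absolute constant $C_0$ such that every polynomial with coefficients $c_j$ in a Hilbert space satisfies
\begin{equation}\label{poly}
\max_{j\le n}\|c_j\|\le C_0^{n+1}\int_{1/e}^e\Big\|\sum_{j=0}^nc_j\xi^j\Big\|\,\d\xi.
\end{equation}
To see this, expand in the Legendre polynomials of $[1/e,e]$. They are bounded by one on that interval, and their coefficients grow at most exponentially with the degree.

\subsection{Propagation of smallness from a corner}\

\begin{proposition}\label{prop-local}
Let $\theta$ be a Brjuno number. There are $C_*$ and $N_*$ such that, with
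\[
\Psi(N)=C_*N\Big(\sqrt N+\log\frac1{\delta(2\Lambda N)}\Big),
\]
the following holds for all integers $N\ge N_*$. If $u\in\cS_M[0,1/N]$ and $\|u(0)\|\le e^N\|u(1/N)\|$, then
\[
\|u(1/N)\|\le e^{\Psi(N)}\int_0^{1/N}\|u(t)\|_{L^2(E)}\,\d t.
\]
\end{proposition}

\begin{proof}
We may assume \eqref{hyp}, and we use the notation of Section \ref{sec-freq}. Let $\ell\ge4$ be a constant, to be chosen in Step 3. Set
\[
W=\Big\lceil\sqrt L+\log\frac1{\delta(2L)}\Big\rceil,\qquad K=\frac{16\ell^2}\alpha W.
\]
Throughout the proof, $N$ is large in terms of $\ell$ and the fixed data. In particular $W\le L$, by Lemma \ref{lem-brjuno}. Note also that $L\le W^2$.

\emph{Step 1. We find an interval on which the frequency is almost constant.} By \eqref{freq-bound} and \eqref{freq-ode}, the function
\[
\tilde\cN(\tau)=\cN(\tau)+C_1L\int_\tau^\infty R
\]
is nonincreasing. For $\tau\ge K$, both the added term and $C_1R\cN$ are at most $Le^{-K/2}\le1$. Thus $0\le\tilde\cN\le2W^2$ there. The interval $[K,2K]$ contains at least $K/(4\ell)$ nonoverlapping intervals of length $2\ell$. On one of them, say $[\tau_0-\ell,\tau_0+\ell]$, the oscillation of $\tilde\cN$ is at most $8\ell W^2/K\le W/(2\ell)$. With $\mu=\cN(\tau_0)$, we get on this interval
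\[
|h'+\mu|\le\frac W{2\ell}+2\le\frac W\ell.
\]
Define
\[
v(s)=e^{\mu s}\,\frac{w(\tau_0+s)}{\|w(\tau_0)\|},\qquad|s|\le\ell.
\]
Then
\begin{equation}\label{v-bound}
\|v(0)\|=1,\qquad\|v(s)\|\le e^W,\qquad\|v(s)\|_1\le\sqrt{2L}\,e^W\le e^{2W}.
\end{equation}
By \eqref{almost},
\begin{equation}\label{v-eq}
v'+(\cH-\mu)v=g,\qquad\|g\|_{-1}\le Ce^{-K/2+2W}\le e^{-4\ell W}.
\end{equation}

\emph{Step 2. We approximate $v$ by Hermite functions of at most $2W+1$ degrees.} Write $v=v^-+v^0+v^+$, where the three terms are the spectral projections of $v$ onto
\[
\cH-\mu<-W,\qquad|\cH-\mu|\le W,\qquad\cH-\mu>W.
\]
By \eqref{v-bound} and \eqref{v-eq},
\[
\pm\frac12\frac{\d}{\d s}\|v^\pm\|^2\le-W\|v^\pm\|^2+e^{(2-4\ell)W}.
\]
We integrate forward from $s=-\ell$ for $v^+$, and backward from $s=\ell$ for $v^-$. This gives
\[
\|v^\pm(s)\|^2\le2e^{-2(\ell-2)W},\qquad|s|\le1.
\]
Write $v^0(0)=\sum_k\varphi_k$ with $\varphi_k\in\mathcal V_k$. The sum runs over at most $2W+1$ consecutive integers, all at most $\mu+W\le2L$. Put
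\[
P(s)=e^{-s(\cH-\mu)}v^0(0)=\sum_ke^{-s(k+d/2-\mu)}\varphi_k.
\]
For $|s|\le1$, we have $\|P(s)\|\le e^W$ and $\|P(s)\|_1\le e^{2W}$. Duhamel's formula gives
\[
\|v^0(s)-P(s)\|\le e^W\sqrt{2L}\,e^{-4\ell W}\le e^{-(\ell-2)W}.
\]
Consequently,
\begin{equation}\label{v-P}
\|v(s)-P(s)\|\le4e^{-(\ell-2)W},\qquad\|v(s)-P(s)\|_1\le2e^{2W},\qquad|s|\le1.
\end{equation}
In particular $\|P(0)\|\ge\frac12$.

\emph{Step 3. We separate the degrees on the faces.} Up to a scalar factor between $e^{-W}$ and $e^W$, the function $P(s)$ is a polynomial of degree at most $2W$ in $\xi=e^{-s}$. Its coefficients are the $\varphi_k$. We apply \eqref{poly} in $L^2(\Pi_i^+)$, and then Lemma \ref{lem-hermite} with $n=2L$. Since $1/\delta(2L)\le e^W$ and $L\le W^2$, we obtain
\begin{equation}\label{sep}
1\le2\sum_k\|\varphi_k\|\le e^{C_2W}\sum_{i=1}^2\int_{-1}^1\|P(s)\|_{L^2(\Pi_i^+)}\,\d s,
\end{equation}
where $C_2\ge0$ does not depend on $\ell$.

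Let $r=r(\tau_0+s)$, so that $r^\alpha\le e^{-\alpha K}\le e^{-\ell W}$. By Lemma \ref{lem-trace} and \eqref{v-P},
\[
\|P(s)\|_{L^2(\Pi_i^+)}\le C\|v(s)\|_{L^2(F_i^r)}+Ce^{-(\ell-4)W/2}.
\]
We choose $\ell=2C_2+6$. The last term then contributes at most $Ce^{-W}\le\frac12$ to the right side of \eqref{sep}. Hence
\begin{equation}\label{v-lower}
\sum_{i=1}^2\int_{-1}^1\|v(s)\|_{L^2(F_i^r)}\,\d s\ge e^{-CW}.
\end{equation}

\emph{Step 4. We return to $u$.} By \eqref{freq-bound}, $\|w(\tau_0)\|\ge e^{-2KL}$ and $\mu\le L$. Since $F_i\subset E\cup\partial\Omega$ and $u$ vanishes on $\partial\Omega$,
\[
\|w(\tau)\|_{L^2(F_i^r)}\le C\|u(t(\tau))\|_{L^2(E)}.
\]
Finally, $\d\tau=2r^{-2}\d t$, and $r^{-2}\le CLe^{4K}$ for $\tau\le2K$. So \eqref{v-lower} implies
\[
\int_0^{1/N}\|u(t)\|_{L^2(E)}\,\d t\ge e^{-CLW}.
\]
As $\|u(1/N)\|\le C$ and $L=\Lambda N$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-corner} $(i)$}\

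Put $\Psi_j=\Psi(2^j)$ and $n_j=\lceil2^{-j}\Psi_{j+1}\rceil$. By Lemma \ref{lem-brjuno}, $\sum_j2^{-j}n_j<\infty$. Given $T>0$, choose $j_0$ such that
\begin{equation}\label{time}
2^{j_0}\ge N_*,\qquad\sum_{j\ge j_0}2^{-j}n_j<T.
\end{equation}
Let $u\in\cS_M[0,T]$ and $\mathcal O=\int_0^T\|u(t)\|_{L^2(E)}\d t$. We claim that $\|u(T)\|\le e^{\Psi_{j_0}}\mathcal O$.

After a translation in time, Proposition \ref{prop-local} says that for $j\ge j_0$ and $2^{-j}\le t\le T$,
\begin{equation}\label{step}
\|u(t)\|>e^{\Psi_j}\mathcal O\quad\Longrightarrow\quad\|u(t-2^{-j})\|>e^{2^j}\|u(t)\|.
\end{equation}
Suppose that the claim is false. Starting from $t=T$, apply \eqref{step} $n_{j_0}$ times with $j=j_0$. We reach a time at which $\|u\|>e^{\Psi_{j_0+1}}\mathcal O$. Then apply it $n_{j_0+1}$ times with $j=j_0+1$, and so on. By \eqref{time}, all the times so obtained lie in $[0,T]$. The norm of $u$ at these times tends to infinity, which contradicts $u\in C([0,T];L^2(\Omega))$. This proves \eqref{obs} with $C_{obs}=e^{\Psi_{j_0}}$.

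If $\theta$ is Diophantine, then $\Psi_j\le C2^{3j/2}$, and the sum in \eqref{time} is at most $C2^{-j_0/2}$. So we can take $2^{j_0}\le C(1+T^{-2})$, which gives the stated constant.\qed

\section{Necessity of the Brjuno condition}

This section proves Theorem \ref{thm-corner} $(ii)$. We use polar coordinates $(r,\vartheta)$ in the disc, with $E=\{\vartheta=0\}\cup\{\vartheta=\pi\theta\}$. Let $\lambda_q$ be the square of the first positive zero of the Bessel function $J_q$. Then $q^2\le\lambda_q\le Cq^2$ for $q\ge1$. Put
\[
f_q(r)=\sum_{k\ge0}\frac{q!\,(-\lambda_q)^kr^{2k}}{4^kk!\,(k+q)!}.
\]
The function $f_q(r)r^q\sin q\vartheta$ is a Dirichlet eigenfunction with eigenvalue $\lambda_q$, and $f_q>0$ on $[0,1)$. If $\theta$ is rational, one of these eigenfunctions vanishes on $E$, and the conclusion is clear.

So let $\theta$ be irrational and not a Brjuno number. For a convergent denominator $q$, let $q^+$ be the next one. Then $|\sin\pi q\theta|\le\pi/q^+$. Let $\mathcal Q$ be the set of denominators with $q^+\ge q^{48}$. Since $\sum_k(\log q_k)/q_k<\infty$, we have
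\begin{equation}\label{diverge}
\sum_{q\in\mathcal Q}\frac{\log q^+}q=\infty.
\end{equation}
All denominators used below exceed a large number $q_*$. The constants $c,C$ depend only on $\theta$. The proof has four steps.

\medskip
\emph{Step 1. We construct modes that almost vanish on $E$.} We have
\[
(r^{2q+1}f_q')'=-\lambda_qr^{2q+1}f_q,\qquad f_q(0)=1,\qquad f_q(1)=0.
\]
Hence $0\le f_q\le1$ and $-Cq\le f_q'\le0$ on $[0,1]$. In particular $f_q\ge\frac12$ on $[0,c/q]$. For $r\ge c/q$, it follows that
\[
-f_q'(r)\ge\frac{\lambda_q}2\int_0^{c/q}s^{2q+1}\d s\ge q^{-3q}.
\]
Therefore
\begin{equation}\label{fq}
q^{-3q}(1-r)\le f_q(r)\le Cq(1-r),\qquad0\le r\le1.
\end{equation}
Fix a smooth function $\eta$ with values in $[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $q\in\mathcal Q$, put $r_q=(q^+)^{-1/4}\le q^{-12}$ and
\[
\Theta_q=\sin q\vartheta-\sin(\pi q\theta)\,\frac{\sin\vartheta}{\sin\pi\theta}\,\eta(r/r_q),\qquad\phi_q=f_q\,r^q\,\Theta_q.
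\]
The function $\phi_q$ is real and smooth, and it vanishes on the unit circle. On $E$, we have $|\Theta_q|\le1$, and $\Theta_q=0$ for $r\ge r_q$. Also $|\Theta_q|+|\partial_\vartheta\Theta_q|\ge\frac12$ everywhere. Together with $f_q\ge\frac12$ on $[0,c/q]$, this gives
\begin{equation}\label{phi}
\sup_E|\phi_q|\le r_q^q,\qquad|\phi_q|+|\nabla\phi_q|\ge\tfrac12f_qr^q,\qquad\|\phi_q\|_{L^2}\ge q^{-2q}.
\end{equation}
The radial function $f_qr^q$ satisfies $(\Delta+\lambda_q)(f_qr^q)=q^2f_qr^{q-2}$. The correction in $\Theta_q$ is supported in $r\ge r_q/2$. Where $\eta'(r/r_q)\ne0$, we have $|(f_qr^q)'|\le Cqr_q^{-1}f_qr^q$. Hence
\begin{equation}\label{phi-err}
|(\Delta+\lambda_q)\phi_q|\le\frac{Cq^2}{q^+r_q^2}\,f_qr^q\le Cq^{-22}f_qr^q.
\end{equation}

\emph{Step 2. We arrange the modes in time.} The mode $\phi_q$ will start with the amplitude $r_q^{-q}$. This amplitude decays at the rate $\lambda_q$, and it reaches $q^{6q}$ after the time
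\[
\ell_q=\frac1{\lambda_q}\Big(\frac q4\log q^+-6q\log q\Big)\ge\frac{q\log q^+}{8\lambda_q}\ge c\,\frac{\log q^+}q.
\]
By \eqref{diverge}, there are $m_1>m_2>\dots>m_n>q_*$ in $\mathcal Q$ with $\sum_j\ell_{m_j}>T$. Put $t_1=0$, $t_{j+1}=t_j+\ell_{m_j}$, and
\[
a_j(t)=r_{m_j}^{-m_j}e^{-\lambda_{m_j}(t-t_j)},\qquad t\ge t_j.
\]
We shall define real functions $v_j$ which equal $a_j\phi_{m_j}$, except that they are switched on just after $t_j$ (if $j>1$) and switched off shortly after $t_{j+1}$ (if $j<n$). Whenever $v_j=a_j\phi_{m_j}$, \eqref{phi} and \eqref{phi-err} give
\begin{equation}\label{pure}
|(\partial_t-\Delta)v_j|\le Cq_*^{-22}(|v_j|+|\nabla v_j|),\qquad\sup_E|v_j|\le1.
\end{equation}

\emph{Step 3. We describe the transition at $t_{j+1}$, for $j<n$.} Write $Q=m_j$, $q=m_{j+1}$ and $s=t-t_{j+1}$. Then $Q\ge q^+\ge q^{48}$. Put $\sigma=12(\log Q)/Q$, so that $1/Q\le\sigma$ and $2\sigma<\ell_q$.

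\emph{Switching on $v_{j+1}$ during $0\le s\le1/Q$.} Near the origin, the old mode is too small to absorb an error, so there we use an exact solution. Let $\zeta$ be a fixed Gevrey function of order $\frac32$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
z(s)=\zeta(Qs)e^{-\lambda_qs},\qquad G(s,r)=\sum_{k\ge0}\frac{q!\,r^{2k}}{4^kk!\,(k+q)!}\,z^{(k)}(s).
\]
Since $\lambda_q\le Q$, we have $|z^{(k)}|\le C(CQ)^kk!^{3/2}$. Also $q!/(k+q)!\le1/k!$. So the series converges with all its derivatives, and $|G|+|\partial_rG|\le C$ for $r\le1/Q$. Termwise differentiation shows that $Gr^q\sin q\vartheta$ solves the heat equation. Moreover $G=0$ for $s\le0$, and $G=zf_q$ for $s\ge1/Q$. We set
\[
v_{j+1}=r_q^{-q}\big[(1-\eta(Qr))\,G+\eta(Qr)\,zf_q\big]\,r^q\,\Theta_q.
\]
This function vanishes for $s\le0$, equals $a_{j+1}\phi_q$ for $s\ge1/Q$, and is bounded by $C$ on $E$.

Since $1/Q<r_q/2$, we have $\Theta_q=\sin q\vartheta$ for $r\le1/Q$. Hence $(\partial_t-\Delta)v_{j+1}=0$ for $r\le1/(2Q)$. For $1/(2Q)\le r\le1/Q$, the error comes only from derivatives of $\eta(Qr)$. For $r\ge1/Q$, it comes from $\zeta'$ and \eqref{phi-err}. Using \eqref{fq} and $r_q^{-q}\le Q^{q/4}$, we get
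\[
|(\partial_t-\Delta)v_{j+1}|\le CQ^3r_q^{-q}(1-r)\le Q^Q(1-r)\qquad\text{for }r\ge\frac1{2Q}.
\]
During this time $v_j=a_j\phi_Q$ with $a_j\ge Q^{6Q}e^{-CQ}$. By \eqref{fq} and \eqref{phi},
\[
|v_j|+|\nabla v_j|\ge Q^{2Q}e^{-CQ}(1-r)\qquad\text{for }r\ge\frac1{2Q}.
\]
Thus, on the whole disc,
\begin{equation}\label{on}
|(\partial_t-\Delta)v_{j+1}|\le Q^{-Q}e^{CQ}(|v_j|+|\nabla v_j|),\qquad0\le s\le1/Q.
\end{equation}

\emph{Switching off $v_j$ during $\sigma\le s\le2\sigma$.} We set
\[
v_j=\big(1-\zeta(s/\sigma-1)\big)a_j\phi_Q\qquad\text{for }s\ge0.
\]
On $[\sigma,2\sigma]$ we have $a_j\le Q^{6Q}e^{-Q^2\sigma}=Q^{-6Q}$, while $v_{j+1}=a_{j+1}\phi_q$ with $a_{j+1}\ge1$. By \eqref{fq}--\eqref{phi-err} and $r^Q\le r^q$, we have on this interval
\begin{equation}\label{off}
|(\partial_t-\Delta)v_j|\le CQ^{2-6Q}(1-r)r^q\le CQ^{2-3Q}(|v_{j+1}|+|\nabla v_{j+1}|).
\end{equation}

\emph{Step 4. We combine the modes.} Define
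\[
u=\sum_{j\text{ odd}}v_j+i\sum_{j\text{ even}}v_j.
\]
This is a smooth function on $[0,T]\times\overline\Omega$, vanishing on the unit circle. At any time at most two of the $v_j$ are nonzero, and they are consecutive. Hence $|u|\ge|v_j|$ and $|\nabla u|\ge|\nabla v_j|$ for every $j$. By \eqref{pure}, \eqref{on} and \eqref{off}, $u$ satisfies \eqref{diff-ineq} once $q_*$ is large in terms of $M$. Also $|u|\le C$ on $[0,T]\times E$.

Let $j$ be such that $t_j\le T<t_{j+1}$. If $v_j$ is fully switched on at time $T$, its amplitude is at least $m_j^{6m_j}$. Otherwise $v_{j-1}(T)=a_{j-1}(T)\phi_Q$ with $Q=m_{j-1}$, and this amplitude is at least $Q^{6Q}e^{-CQ}$. In both cases \eqref{phi} gives $\|u(T)\|_{L^2}\ge q_*^{q_*}$. Letting $q_*\to\infty$ completes the proof.\qed

\begin{remark}
All the functions above are odd in $\vartheta$. Restricted to the upper half-disc, they show the same failure for a single radius that meets the flat part of the boundary at the angle $\pi\theta$.
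\end{remark}

\section{Cross-sections and examples}

\begin{proof}[Proof of Theorem \ref{thm-section}]
$(i)$ By transversality, both $\Sigma$ and $\partial\Omega$ contain a face at $p\in\Gamma$. So $\Sigma$ has a corner of angle $\pi\theta(p)$, and Theorem \ref{thm-corner} $(i)$ applies. If the continuous function $\theta$ is not locally constant on the manifold $\Gamma$, its range contains an interval, and hence a Diophantine number.

$(ii)$ Let $\rho\in C^\infty(\overline\Omega)$ be positive in $\Omega$ and equal to $\dist(\cdot,\partial\Omega)$ near the boundary. Multiplying $\psi$ by a positive function, we may assume that $|\nabla\psi|=1$ on $\Gamma$. The function $\theta$ is constant on each of the finitely many components of $\Gamma$. Near a component, choose an integer $q\ge2$ with $q\theta\in\Z$, and put
\[
z=\frac{\rho e^{i\pi\theta}-\psi}{\sin\pi\theta},\qquad\phi_0=\im z^q.
\]
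Then $z\in\R$ on $\partial\Omega$ and $z\in e^{i\pi\theta}\R$ on $\Sigma$, so $\phi_0$ vanishes on both. On $\Gamma$ we have $\nabla\rho\cdot\nabla\psi=\cos\pi\theta$. It follows that $\nabla\re z$ and $\nabla\im z$ are orthonormal there. In a small neighborhood $U$ of $\Gamma$, we thus have $|z|\asymp\dist(\cdot,\Gamma)$ and $\nabla z\cdot\nabla z=O(|z|)$. Therefore
\begin{equation}\label{edge}
|\Delta\phi_0|\le C|z|^{q-1}\le C|\nabla\phi_0|\qquad\text{in }U.
\end{equation}
Choose smooth cutoffs $\chi_1,\chi_2$ supported in $U$, with $\chi_2=1$ near $\Gamma$ and $\chi_1=1$ near the support of $\chi_2$. If $\Gamma$ is empty, take both equal to zero. Set
\[
\phi=\chi_1\phi_0+i(1-\chi_2)\rho\psi.
\]
This function vanishes on $\Sigma\cup\partial\Omega$. We have $|\phi|+|\nabla\phi|>0$ on $\overline\Omega\setminus\Gamma$. On the support of $\chi_2$ this follows from \eqref{edge}. Elsewhere it holds because $\rho\psi$ has no critical zero outside $\Gamma$. Near $\Gamma$ we have $\phi=\phi_0$. By \eqref{edge} and compactness, $|\Delta\phi|\le M(|\phi|+|\nabla\phi|)$ in $\Omega$ for some $M$. So $\phi$ is the required stationary solution.
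\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ex}]
$(i)$ A hyperplane of symmetry lies in the nodal set of an odd eigenfunction, so its section is not observable. Conversely, write $\Omega=\{x\cdot Bx<1\}$, where $B$ is positive definite with distinct eigenvalues. Consider a section with unit normal $e$. Its center $x_0$ satisfies $Bx_0=\kappa e$ for some $\kappa\in\R$, and for some $c>0$,
\[
\Gamma=\{x_0+v:\ v\perp e,\ v\cdot Bv=c\}.
\]
This set is connected, as $d\ge3$. At $x_0+v$, the contact angle satisfies
\[
\cot\pi\theta=-\frac{\kappa+e\cdot Bv}{|Bv-(e\cdot Bv)e|}.
\]
Suppose that it is constant. Comparing $v$ with $-v$ gives $e\cdot Bv=0$ for all $v\perp e$, so $e$ is an eigenvector of $B$. Next, $|Bv|$ takes different values at two eigenvectors $v\perp e$ with distinct eigenvalues. This forces $\kappa=0$, so the hyperplane is a hyperplane of symmetry. In every other case, Theorem \ref{thm-section} $(i)$ applies.

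$(ii)$ Sections \ref{sec-freq} and \ref{sec-corner} use the domain only through \eqref{energy}, \eqref{FI} and \eqref{local}. For the equation \eqref{heat} on the square, \eqref{energy} is standard, and \eqref{FI} is known for all bounded convex domains \cite{AEWZ}. Odd reflection in the sides gives \eqref{local} with $A=I$ near every point, including the vertices. So Theorem \ref{thm-corner} $(i)$ holds on the square when $M=0$.

A line of slope $\tan\pi\theta$ forms with some side a corner whose angle, divided by $\pi$, is $\pm\theta$ or $\frac12\pm\theta$ modulo $1$. We have $\dist(m(\frac12\pm\theta),\Z)\ge\frac12\dist(2m\theta,\Z)$. By Lemma \ref{lem-brjuno}, all these numbers are Brjuno numbers if $\theta$ is.

Suppose that the slope is algebraic and $\theta$ is irrational. Then $\xi=e^{2\pi i\theta}$ is algebraic and is not a root of unity. Baker's theorem on linear forms in logarithms \cite[Theorem 3.1]{Baker} gives $|\xi^m-1|\ge m^{-C}$ for $m\ge2$. So $\theta$ is Diophantine.

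Finally, the parabola meets the upper side at $(1,1)$ with slope $2$. Here $\xi=(-3+4i)/5$ is not an algebraic integer, and hence not a root of unity. The angle is therefore Diophantine.
\end{proof}

\section{Application to control}\label{sec-control}

Let $E$ have a corner of angle $\pi\theta$, where $\theta$ is a Brjuno number. Let $F_1,F_2$ be its faces, shrunk as in Section \ref{sec-freq}, and put $F=(F_1\cup F_2)\cap\Omega\subset E$. For $f\in L^2(F)$, let $f\delta_F$ be the functional $\varphi\mapsto\int_Ff\varphi$. By the trace theorem, it belongs to $H^{-1}(\Omega)$. Solutions below lie in $C([0,T];L^2)\cap L^2(0,T;H_0^1)$, and all data are real.

\begin{theorem}\label{thm-control}
Let $T>0$ and $y_0\in L^2(\Omega)$.

$(i)$ Let $|a|,|b|\le M$. There is $f\in L^\infty(0,T;L^2(F))$ such that the solution of
\[
\partial_ty=\Delta y-\dv(by)+ay+f\delta_F,\qquad y|_{\partial\Omega}=0,\qquad y(0)=y_0
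\]
satisfies $y(T)=0$. The norm of $f$ is at most $C\|y_0\|_{L^2(\Omega)}$, where $C$ depends only on $\Omega$, $F$, $T$ and $M$.

$(ii)$ The same holds for $\partial_ty=\Delta y+G(y)+f\delta_F$, if $G\in C^1(\R)$, $G(0)=0$ and $|G'|\le M$.
\end{theorem}

\begin{proof}
$(i)$ Let $\varphi$ solve $-\partial_t\varphi=\Delta\varphi+b\cdot\nabla\varphi+a\varphi$ with the Dirichlet condition and $\varphi(T)\in L^2(\Omega)$. Then
\begin{equation}\label{dual}
\int_\Omega y(T)\varphi(T)=\int_\Omega y_0\varphi(0)+\int_0^T\!\!\int_Ff\varphi.
\end{equation}
Apply Theorem \ref{thm-corner} $(i)$ to $F_1\cup F_2$ and to $\varphi(T-\cdot)$. It shows that the linear map
\[
\varphi|_{(0,T)\times F}\longmapsto-\int_\Omega y_0\varphi(0)
\]
is well defined on a subspace of $L^1(0,T;L^2(F))$, with norm at most $C_{obs}\|y_0\|$. By the Hahn--Banach theorem, it is represented by some $f\in L^\infty(0,T;L^2(F))$ with the same bound. Since $\varphi(T)$ is arbitrary, \eqref{dual} gives $y(T)=0$.

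$(ii)$ We use the standard fixed point argument. For $z\in L^2((0,T)\times\Omega)$, put $a_z=\int_0^1G'(sz)\,\d s$. Let $\mathcal T(z)$ be the set of states $y$ in $(i)$, with $a=a_z$ and $b=0$, such that $y(T)=0$ and $\|f\|\le C_{obs}\|y_0\|$. This set is nonempty and convex. All these states are bounded in $L^2(0,T;H^1_0)\cap H^1(0,T;H^{-1})$, uniformly in $z$. So they lie in a fixed compact convex subset of $L^2((0,T)\times\Omega)$.

The graph of $\mathcal T$ is closed. Indeed, if $z_n\to z$, then along a subsequence $a_{z_n}\to a_z$ boundedly almost everywhere and the controls converge weakly-$*$, so we can pass to the limit in the equation. The Kakutani--Fan theorem gives $y\in\mathcal T(y)$. Since $a_yy=G(y)$, this is the required solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang and C. Zhang, Observability inequalities and measurable sets, J. Eur. Math. Soc. 16 (2014), 2433--2475.

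\bibitem{Baker} A. Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem{Brjuno} A. D. Brjuno, Analytic form of differential equations, Trans. Moscow Math. Soc. 25 (1971), 131--288.

\bibitem{BM} N. Burq and I. Moyano, Propagation of smallness and control for heat equations, J. Eur. Math. Soc. 25 (2023), 1349--1377.

\bibitem{CZ} C. Castro and E. Zuazua, Unique continuation and control for the heat equation from an oscillating lower dimensional manifold, SIAM J. Control Optim. 43 (2004/05), 1400--1434.

\bibitem{Cheng} S. Y. Cheng, Eigenfunctions and nodal sets, Comment. Math. Helv. 51 (1976), 43--55.

\bibitem{Dolecki} S. Dolecki, Observability for the one-dimensional heat equation, Studia Math. 48 (1973), 291--305.

\bibitem{DM} T. Duyckaerts and L. Miller, Resolvent conditions for the control of parabolic equations, J. Funct. Anal. 263 (2012), 3641--3673.

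\bibitem{ER} P. Ebenfelt and H. Render, The Goursat problem for a generalized Helmholtz operator in the plane, arXiv:math/0703111.

\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, Doubling properties of caloric functions, Appl. Anal. 85 (2006), 205--223.

\bibitem{FGJ} A. Fern\'andez-Bertolin, K. Gr\"ochenig and Ph. Jaming, From Heisenberg uniqueness pairs to properties of the Helmholtz and Laplace equations, arXiv:1711.05520.

\bibitem{FCG} E. Fern\'andez-Cara and S. Guerrero, Global Carleman inequalities for parabolic systems and applications to controllability, SIAM J. Control Optim. 45 (2006), 1395--1446.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GL} J. Galkowski and M. L\'eautaud, Control from an interior hypersurface, arXiv:1711.03939.

\bibitem{GLMO} A. W. Green, K. Le Balc'h, J. Martin and M.-A. Orsoni, On the dimension of observable sets for the heat equation, arXiv:2407.20954.

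\bibitem{HWW} S. Huang, G. Wang and M. Wang, Observability inequality, log-type Hausdorff content and heat equations, arXiv:2411.11573.

\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{Meshkov} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, Math. USSR-Sb. 72 (1992), 343--361.

\bibitem{Phung} K. D. Phung, Carleman commutator approach in logarithmic convexity for parabolic equations, Math. Control Relat. Fields 8 (2018), 899--933.

\bibitem{Poon} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996), 521--539.

\bibitem{Samb} E. H. Samb, Internal null-controllability of the $N$-dimensional heat equation in cylindrical domains, C. R. Math. Acad. Sci. Paris 353 (2015), 925--930.

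\bibitem{WZ} M. Wang and C. Zhang, Observability from measurable sets for heat equations with bounded space-time potentials, arXiv:2611.16811.

\bibitem{Xie} S. Xie, Observability inequalities for heat equations with critical log-type Hausdorff content, arXiv:2612.09649.

\bibitem{Yoccoz} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}

\end{document}
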